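\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\upshape(\itshape\roman*\upshape)}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\let\eps=\varepsilon
\let\phi=\varphi
\let\rho=\varrho
\let\sm=\smallsetminus
\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}

\begin{document}

\title[Tight Hamiltonian cycles in sparse inseparable hypergraphs]{Tight Hamiltonian cycles in sparse inseparable hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
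We give a sufficient condition for tight Hamiltonian cycles in $k$-uniform hypergraphs, and hence for powers of Hamiltonian cycles in graphs, which assumes neither density, nor regularity, nor global expansion. It asks for a perfect fractional matching that is polylogarithmically spread, robustly aperiodic, and inseparable, where a cut into two large parts only needs to have polylogarithmic weight. For graphs the condition is necessary up to a polylogarithmic factor in the power of the cycle. It contains the approximate P\'osa--Seymour theorem and the theorem of Ebsen, Maesaka, Reiher, Schacht, and Sch\"ulke on powers of cycles in uniformly dense and inseparable graphs. It also shows that in a connected graph of polylogarithmic minimum degree it suffices to impose their assumptions on the vertex neighbourhoods.
\end{abstract}

\maketitle

\section{Introduction}

We look for conditions that force a spanning cyclic structure in a graph or hypergraph which may be very sparse. A \emph{tight path} or \emph{tight cycle} in a $k$-uniform hypergraph is a linear or cyclic sequence of distinct vertices in which any $k$ consecutive ones form an edge, and the cycle is \emph{Hamiltonian} if it contains all vertices. For a graph $G$ let $K_k(G)$ be the hypergraph of its cliques of order $k$. A tight Hamiltonian cycle in $K_{r+1}(G)$ is the same thing as the \emph{$r$-th power of a Hamiltonian cycle} in $G$.

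The classical conditions concern the minimum degree. The theorems of Dirac~\cite{Dirac} and of Hajnal and Szemer\'edi~\cite{HS} led to the conjectures of P\'osa and Seymour, which were proved for large graphs in~\cite{KSS}.

\begin{thm}[Koml\'os, S\'ark\"ozy \& Szemer\'edi 1998]\label{thm:KSS}
For every $r$ and all large $n$, every $n$-vertex graph $G$ with $\delta(G)\ge\frac r{r+1}n$ contains the $r$-th power of a Hamiltonian cycle.\qed
\end{thm}

Staden and Treglown~\cite{ST} showed that a lower degree suffices if the edges are evenly distributed, and in~\cite{EMRSS} the degree condition was replaced by a condition on cuts. An $n$-vertex graph $G=(V,E)$ is \emph{$(\rho,d)$-dense} if $e(U)\ge d|U|^2/2-\rho n^2$ for all $U\subseteq V$, and \emph{$\mu$-inseparable} if $e(U,V\sm U)\ge\mu|U||V\sm U|$ for all $U\subseteq V$.

\begin{thm}[Ebsen, Maesaka, Reiher, Schacht \& Sch\"ulke 2020]\label{thm:EMRSS}
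For all $d,\mu\in(0,1]$ and $r$ there is $\rho>0$ such that every large $(\rho,d)$-dense and $\mu$-inseparable graph contains the $r$-th power of a Hamiltonian cycle.\qed
\end{thm}

These authors asked for one condition behind both Theorem~\ref{thm:EMRSS} and the approximate form of Theorem~\ref{thm:KSS}. For dense hosts an answer was given by Lang and Sanhueza-Matamala~\cite{LS1,LS2} (see also Maesaka~\cite{Maesaka}). Their \emph{Hamilton frameworks} consist of robust forms of three properties: a perfect fractional matching, connectivity, and aperiodicity. That theory needs $\Omega(n^k)$ edges. For sparse hosts there are strong results on ordinary Hamiltonian cycles in expanders~\cite{DMMPS,BJ,Muyesser} and in Dirac subgraphs of powers of cycles~\cite{LMSS}, and there are results on powers of cycles in pseudorandom graphs of polynomial degree~\cite{ABHKP}.

We show that quantitative forms of the three properties suffice in every hypergraph, without any assumption on the density. Let $H=(V,E)$ be $k$-uniform and let $w\colon E\to\mathbb R_{\ge0}$. For $B\subseteq V$ and $X\subseteq E$ let $\deg_X(B)$ be the total weight of the edges of $X$ containing $B$, and put $\deg=\deg_E$. An \emph{ordered edge} is an ordering of an edge $e$, and it gets the weight $w(e)/k!$. A \emph{line} in direction $i\in[k]$ consists of all ordered edges with prescribed entries outside position $i$. The \emph{boundary} of a set $X$ of ordered edges is
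\[
\partial X=\sum_{\text{lines }\Lambda}\min\{w(\Lambda\cap X),\,w(\Lambda\sm X)\}\,.
\]
We identify a set $X\subseteq E$ with the set of all orderings of its members. Then $\partial X$ is the sum of $\min\{\deg_X(\sigma),\deg_{E\sm X}(\sigma)\}$ over all $(k-1)$-sets $\sigma$. A set of ordered edges \emph{splits} an edge if it contains some but not all of its orderings.

\begin{dfn}\label{dfn:fw}
A \emph{$(K,D)$-framework} on $H$ is a weighting $w$ with $\deg(v)=1$ for all $v\in V$ and all nonzero weights at least $e^{-K}$, which is
\begin{enumerate}
\item \emph{spread}: $w(e)\le\deg(\sigma)/D$ for every edge $e$ and every $(k-1)$-set $\sigma\subseteq e$;
\item \emph{inseparable}: $\partial X\ge\frac1K\min\{w(X),w(E\sm X),D\}$ for every $X\subseteq E$;
\item \emph{aperiodic}: $\partial X\ge\frac1K\,w(\{e\colon X\text{ splits }e\})$ for every set $X$ of ordered edges.
\end{enumerate}
\end{dfn}

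\begin{thm}\label{thm:main}
For every $k\ge2$ there is $M$ with the following property. If a $k$-uniform hypergraph on $n\ge M$ vertices has a $(K,D)$-framework with $K\ge\log n$ and $D\ge K^M$, then it contains a tight Hamiltonian cycle.
\end{thm}

The main point is the truncation at $D$ in the inseparability condition. Putting the weight $1/k$ on the edges of a tight Hamiltonian cycle gives a perfect fractional matching in which every nontrivial cut has boundary at least $2/k$. Theorem~\ref{thm:main} asks only for a polylogarithmic boundary, even when both sides have weight $\Omega(n)$. Thus the hypergraph may have $n(\log n)^{O(1)}$ edges, diameter $n/(\log n)^{O(1)}$, and very uneven degrees, and its links need not be connected. For $k=2$ aperiodicity says that no part of the graph is close to being a bipartite component.

The closest predecessor of Theorem~\ref{thm:main} in the sparse setting is a theorem of Brada\v c and Janzer~\cite{BJ}, reproved with better bounds by M\"uyesser~\cite{Muyesser}. It states that regular sublinear expanders of large polylogarithmic degree are Hamiltonian if they are bipartite or far from bipartite. The second case corresponds to $k=2$, uniform weights, and no truncation.

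Our second result shows how much Definition~\ref{dfn:fw} covers.

\begin{thm}\label{thm:ex}
For all $k\ge2$, $M\ge1$, and $\eps,d,\mu\in(0,1]$ there are $\rho>0$ and $n_0$ such that the following holds for $n\ge n_0$ and $K=(k+1)\log n$. If $G$ is an $n$-vertex graph, then $K_k(G)$ has a $(K,K^M)$-framework in each of the following cases.
\begin{enumerate}
\item\label{ex:deg} $\delta(G)\ge(1-1/k+\eps)n$.
\item\label{ex:dense} $G$ is $(\rho,d)$-dense and $\mu$-inseparable.
\item\label{ex:local} $G$ is connected, $\delta(G)\ge(\log n)^{M+1}$, and the neighbourhood of every vertex induces a $(\rho,d)$-dense and $\mu$-inseparable graph.
\item\label{ex:power} $G$ contains the $m$-th power of a Hamiltonian cycle for some $m\ge(\log n)^{M+1}$.
\end{enumerate}
\end{thm}

By~\ref{ex:deg} and~\ref{ex:dense}, Theorem~\ref{thm:main} is a common generalisation of the kind asked for in~\cite{EMRSS}. By~\ref{ex:local}, Theorem~\ref{thm:EMRSS} has a local version for sparse graphs, in which the only global assumption is connectivity. By~\ref{ex:power}, for \emph{all} large graphs the existence of a framework lies between containing a polylogarithmic power and containing the $(k-1)$-st power of a Hamiltonian cycle.

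\subsection*{Organisation}
In Section~\ref{sec:fw} we find expanding pieces in a framework and study how random walks pass between them. In Section~\ref{sec:abs} we prove Theorem~\ref{thm:main} by the absorption method of R\"odl, Ruci\'nski, and Szemer\'edi~\cite{RRS}. Theorem~\ref{thm:ex} is proved in Section~\ref{sec:ex}, and Section~\ref{sec:rem} contains some open problems.

\section{Properties of frameworks}\label{sec:fw}

Throughout Sections~\ref{sec:fw} and~\ref{sec:abs} we fix $H$ and $w$ as in Theorem~\ref{thm:main} and discard the edges of weight zero. Decreasing $D$, we may assume $D=K^M$. Note that $D\le n\le e^K$ and $w(E)=n/k$. The letter $\sigma$ always denotes a $(k-1)$-subset of an edge, and two edges are \emph{adjacent} if they contain a common such set. Set
\[
\theta=D^{-1/(50k)}\,.
\]
We write $x\lesssim y$ if $x\le K^cy$ for some $c$ which depends on $k$ but not on $M$. Only boundedly many such exponents occur. Hence, by choosing $M$ large, we may assume that $K$ is large and that every hidden factor is at most $\theta^{-1/2}$.

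Given a set $X$ of ordered edges, we call the lighter of the two parts of a line its \emph{minority}, breaking ties arbitrarily. The ordered edges lying in some minority have total weight at most $\partial X$. Let $X^{(j)}$ be the set of edges with at least $j$ orderings in $X$. Each of the $k!$ lines belonging to $\sigma$ contains exactly one ordering of every edge $e\supseteq\sigma$. So all those $e$ which avoid the minorities of these lines have the same number of orderings in $X$. This shows, for any weighting, that
\begin{equation}\label{eq:sym}
\partial X^{(j)}\le k!\,\partial X\,.
\end{equation}

\subsection{Hubs}
For $C\subseteq E$ let $\partial_C$ denote the boundary for the restriction of $w$ to $C$.

\begin{lemma}\label{lem:hubs}
There is a family $\cC$ of disjoint subsets of $E$, called \emph{hubs}, such that
\begin{enumerate}
\item\label{h:deg} for every hub $C$ and every $\sigma$, either $\deg_C(\sigma)=0$ or $\deg_C(\sigma)\ge\deg(\sigma)/(2k+1)$;
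\item\label{h:big} $w(C)\ge D/(2k)$ for every hub $C$;
\item\label{h:in} $\partial_CX\gtrsim w(X)$ for every set $X$ of ordered edges of a hub $C$ with $w(X)\le w(C)/2$;
\item\label{h:out} $\partial X\gtrsim w(X)$ for every set $X$ of ordered edges outside the hubs.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\eta=K^{-3}$ and $g(s)=\min\{2ks,1-s\}$, and for $X\subseteq E$ let
\[
B(X)=\sum_\sigma\deg(\sigma)\,g\big(\deg_X(\sigma)/\deg(\sigma)\big)\,.
\]
Then $\partial X\le B(X)\le2k\,\partial X$. As long as some nonempty $X\subseteq E$ outside the hubs chosen so far has $\partial X\le\eta w(X)$, we take as a new hub a nonempty $C\subseteq X$ minimising $B(C)/w(C)+\eta\log w(C)$. At the end~\ref{h:out} holds, by~\eqref{eq:sym} with $j=1$.

For such a hub $C$ the ratio $r=B(C)/w(C)$ is at most $2k\eta+\eta\log(ne^K)\le3K^{-2}$, and
\begin{equation}\label{eq:min}
B(Y)\ge w(Y)\big(r+\eta\log(w(C)/w(Y))\big)\qquad\text{for all }Y\subseteq C\,,
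\end{equation}
where the right-hand side is zero for $Y=\varnothing$. Suppose $0<\deg_C(\sigma)\le\deg(\sigma)/(2k+1)$. Deleting the edges containing $\sigma$ lowers $w(C)$ by $\deg_C(\sigma)$, and it lowers $B(C)$ by at least $(2k-(k-1))\deg_C(\sigma)$. This contradicts~\eqref{eq:min} and proves~\ref{h:deg}. Since $\partial C\le3w(C)/K^2$, inseparability gives $\min\{w(E\sm C),D\}<w(C)$, and~\ref{h:big} follows.

Let $Y\subseteq C$ with $w(Y)\le w(C)/2$. From $g(s)+g(s')-g(s+s')\le(2k+1)\min\{s,s'\}$ and~\eqref{eq:min} we obtain
\[
(2k+1)\,\partial_CY\ge B(Y)+B(C\sm Y)-B(C)\ge\eta\,w(Y)\log2\,.
\]
Together with~\eqref{eq:sym} this gives~\ref{h:in} whenever $w(X^{(1)})\le0.9\,w(C)$ or $w(X^{(k!)})\ge0.1\,w(C)$. Otherwise $X$ splits edges of weight at least $0.8\,w(C)$, and aperiodicity yields $\partial_CX\ge\partial X-\partial C\ge w(C)/(2K)$.
\end{proof}

An \emph{update} of an ordered edge at position $i$ replaces it by a member of its line in direction $i$, and it \emph{draws} the vertex which is put in position $i$. A \emph{schedule} is a sequence of positions. It is \emph{fair} if every position occurs among any $2k$ consecutive terms. A \emph{walk} $x^0,\dots,x^t$ following a schedule arises by updating these positions in turn. It is \emph{simple} if the entries of $x^0$ and the $t$ drawn vertices are all distinct. A simple walk following the \emph{cyclic} schedule $1,2,\dots,k,1,2,\dots$ is a tight path.

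In the \emph{free} random walk each update chooses a member of the line with probability proportional to $w$. The \emph{guided} walk does the same until it enters a hub, and from then on it chooses only among the members in that hub. Free updates, and guided updates within a hub, are reversible with respect to $w$. Both draw any given vertex with probability at most $(2k+1)/D$.

\begin{lemma}\label{lem:mix}
There is an integer $T_0$ with $K\le T_0\lesssim1$ such that the following holds for every fair schedule of length $t\ge T_0$. From any start, the free walk avoids all hubs with probability at most $e^{-K}$. If $x$ and $y$ are ordered edges of a hub $C$, then the guided walk from $x$ ends in $y$ with probability $(1\pm\frac12)w(y)/w(C)$.
\end{lemma}

\begin{proof}
Averaging over the lines in direction $i$ is an orthogonal projection $P_i$ of $L^2(w)$. The flow of the reversible chain $\frac1k\sum_iP_i$ out of a set $X$ is at least $\partial X/(2k)$. So Lemma~\ref{lem:hubs}\,\ref{h:out} and Cheeger's inequality for killed chains~\cite{LaSo} give $\sum_i\|f-P_if\|^2\gtrsim\|f\|^2$ for every $f$ vanishing on the hubs.

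Apply to such an $f$ the projections $P_i$ of $2k$ consecutive terms of a fair schedule, each followed by the projection which sets the values on the hubs to zero. If $\|f\|^2$ drops by $\delta^2$ altogether, then each of these $4k$ steps moves the function by at most $\delta$. Hence $f$ is within $4k\delta$ of the range of every $P_i$, and so $\delta^2\gtrsim\|f\|^2$. Since all ordered edges have weight at least $e^{-K}/k!$ and $w(E)\le e^K$, iterating proves the first assertion. The second follows in the same way from Lemma~\ref{lem:hubs}\,\ref{h:in}, with functions of mean zero on $C$.
\end{proof}

\subsection{Cuts between hubs}
Let $f_e(C)$ be the probability that the guided walk with the cyclic schedule, started from a uniformly random ordering of $e$, eventually enters the hub $C$. Let $f_\sigma$ be the $w$-weighted average of $f_e$ over $e\supseteq\sigma$. We define a weighted graph on $\cC$ by $c(C,C')=\sum_\sigma\deg(\sigma)f_\sigma(C)f_\sigma(C')$. Below, $Z$ always denotes a nonempty proper subset of $\cC$. Its cut has weight
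\[
c(Z)=\sum_\sigma\deg(\sigma)f_\sigma(Z)\big(1-f_\sigma(Z)\big)\,.
\]
Put $\phi_Z(e)=\max_{\sigma\subseteq e}|f_e(Z)-f_\sigma(Z)|$. A random variable in $[0,1]$ with mean $m$ has mean absolute deviation at most $2m(1-m)$. Thus, for adjacent $e$ and $e'$,
\begin{equation}\label{eq:phi}
|f_e(Z)-f_{e'}(Z)|\le\phi_Z(e)+\phi_Z(e')\,,\qquad\text{and}\qquad\sum_{e\in E}w(e)\phi_Z(e)\le2c(Z)\,.
\end{equation}
A set of ordered edges \emph{separates} $Z$ if it contains the hubs in $Z$ and avoids all other hubs.

\begin{lemma}\label{lem:cut}
Some set $X$ separating $Z$ has $\partial X\le2c(Z)$, and every such set has $\partial X\gtrsim c(Z)$. Moreover, $c(Z)\gtrsim D$.
\end{lemma}

\begin{proof}
For $0<t<1$ the sets $X_t=\{e\colon f_e(Z)>t\}$ separate $Z$, and
\[
\int_0^1\partial X_t\,dt\le\sum_\sigma\sum_{e\supseteq\sigma}w(e)|f_e(Z)-f_\sigma(Z)|\le2c(Z)\,.
\]
By inseparability and Lemma~\ref{lem:hubs}\,\ref{h:big}, every separating $X\subseteq E$ has $\partial X\ge D/(2kK)$. This proves the first and the last claim.

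For the second claim we may assume $X\subseteq E$, by~\eqref{eq:sym}. Start the free walk from the measure $w$. A given step crosses between $X$ and $E\sm X$ with measure at most $2\partial X$, so Lemma~\ref{lem:mix} gives $\sum_ew(e)|f_e(Z)-1_X(e)|\le2T_0\,\partial X+1\lesssim\partial X$. Finally, $c(Z)$ exceeds $\partial X$ by at most $k$ times this sum.
\end{proof}

We need two known facts about the cuts of a connected weighted graph on $N$ vertices. Here $N=|\cC|\le n$. First, at most $(2N)^{2j}$ cuts have weight at most $j$ times the minimum, by a theorem of Karger and Stein~\cite{KS}. Since $c(Z)\gtrsim D$, this implies
\begin{equation}\label{eq:karger}
\sum_Z\exp\big(-\theta^5c(Z)\big)\le e^{-K}\,.
\end{equation}
Second, by a theorem of R\"acke~\cite{Racke} there is a family $\cZ$ of $N^{O(1)}$ cuts, namely those of his decomposition trees, such that every $h\colon\cC\to\mathbb R$ with sum zero satisfies
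\begin{equation}\label{eq:racke}
\max_Z\frac{|h(Z)|}{c(Z)}\le O(\log N)\,\max_{Z\in\cZ}\frac{|h(Z)|}{c(Z)}\,.
\end{equation}

The next lemma shows that every cut is crossed by many simple walks. Fix a two-sided infinite fair schedule with a period $\pi\le2k$. The free walk defines a measure on two-sided walks under which every $x^s$ is distributed according to $w$. An \emph{excursion} is a walk $x^s,\dots,x^t$ with $0\le s<\pi$ which follows this schedule, begins and ends in distinct hubs, and visits no hub in between.

\begin{lemma}\label{lem:exc}
The simple excursions of length at most $2T_0$ from $Z$ to $\cC\sm Z$ have total measure $\gtrsim c(Z)$.
\end{lemma}

\begin{proof}
Let $a_s$ indicate that the last hub visited up to time $s$ lies in $Z$, and let $b_s$ indicate that the first hub visited from time $s$ on lies in $Z$. Let $\omega$ be the measure of all excursions from $Z$ to $\cC\sm Z$. Summing $b_s-b_{s+1}$ over a period shows that the excursions in the other direction have measure $\omega$ as well. So $b_s\ne b_{s+1}$ has measure at most $2\omega$. By Lemma~\ref{lem:mix}, $a_s\ne b_s$ has measure at most $2T_0\omega+1$.

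Let $X_s$ be the set of all $x$ with $\PP(b_s=1\mid x^s=x)>1/2$. Given $x^s$, the variables $a_s$ and $b_s$ are independent. Hence $1_{X_s}(x^s)\ne b_s$ has no larger measure than $a_s\ne b_s$, and so $1_{X_s}(x^s)\ne1_{X_{s+1}}(x^{s+1})$ has measure $\lesssim\omega+1$. Consider a line in the direction of this update, and suppose that $X_s$ and $X_{s+1}$ occupy the proportions $\alpha$ and $\beta$ of it. Conditionally on this line, the last event has probability $\alpha(1-\beta)+\beta(1-\alpha)$. This is at least $\min\{\alpha,1-\alpha\}$, and it is at least half the proportion of $X_s\triangle X_{s+1}$. Thus both $w(X_s\triangle X_{s+1})$ and the contribution of this direction to $\partial X_s$ are $\lesssim\omega+1$. By fairness, $\partial X_0\lesssim\omega+1$. Since $X_0$ separates $Z$, Lemma~\ref{lem:cut} gives $\omega\gtrsim c(Z)$.

The excursions longer than $2T_0$ have measure at most $2k$. Take a separating set $X$ with $\partial X\le2c(Z)$. Every excursion from $Z$ to $\cC\sm Z$ passes through a minority for $X$. Given the walk at one time, its past and future are free walks, and they repeat a vertex within $2T_0$ steps with probability $\lesssim1/D$. So the short excursions which are not simple have measure $\lesssim c(Z)/D$.
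\end{proof}

\subsection{Deleting vertices}
Aperiodicity allows us to repair the fractional matching after deleting a thinly spread set.

\begin{lemma}\label{lem:repair}
Suppose that $U\subseteq V$ satisfies $\sum_{u\in U}w(\sigma+u)\le K^{-2}\deg(\sigma)$ for every $\sigma$. Then $H-U$ has a weighting $w'$ with all vertex degrees $1$ and $w/2\le w'\le3w/2$.
\end{lemma}

\begin{proof}
For $y\colon V\to\mathbb R$ write $y(e)=\sum_{v\in e}y(v)$, and let $X_t$ be the set of ordered edges $x$ with $y(x_1)>t$. Only lines in direction $1$ contribute to $\partial X_t$. Comparing $y(x_1)$ with the constant $-y(x_2)-\dots-y(x_k)$ on each of them gives $\int\partial X_t\,dt\le\sum_ew(e)|y(e)|$. By aperiodicity, $\sum_ew(e)(\max_ey-\min_ey)\le K\sum_ew(e)|y(e)|$. Therefore
\[
\sum_v|y(v)|=\sum_ew(e)\sum_{v\in e}|y(v)|\le(kK+1)\sum_ew(e)|y(e)|\,.
\]
In $H-U$ a vertex $v$ has degree $1-r(v)$ with $0\le r(v)\le k/K^2$. So if $y$ vanishes on $U$, then
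\[
\frac12\sum_{e\cap U=\varnothing}w(e)|y(e)|\ge\frac12\Big(\frac1{kK+1}-\frac k{K^2}\Big)\sum_v|y(v)|\ge\sum_{v\notin U}r(v)y(v)\,.
\]
By the separation theorem, $r$ is the degree vector of a signed weighting of $H-U$ which is bounded by $w/2$ in absolute value. We add it to $w$.
\end{proof}

\section{Absorption method and tight Hamiltonian cycles}\label{sec:abs}

The proof of Theorem~\ref{thm:main} has the usual three parts:
\begin{enumerate}
\item choosing a reservoir through which paths can be connected,
\item building a structure that absorbs any subset of the reservoir, and
\item covering almost all other vertices by few paths.
\end{enumerate}
However, prescribed ends can only be connected inside a hub, many vertices may lie in no hub, and we cannot rely on any bounded configuration to serve as an absorber. The absorber for a vertex will therefore lead from one hub to another. Using it creates an imbalance, which we correct by a flow through a network of \emph{wires} between the hubs. As in~\cite{BJ}, connections are made by conditioned random walks. Our switches are hypergraph versions of the comparators in the sorting networks and Hamilton routers of~\cite{HMMP,Muyesser}.

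\subsection{Reservoir Lemma}
Put $T=3K^2T_0$, $L=50T$, and $p=\theta^3$. We shall work in a set $S$ which is either $V$ or the reservoir $R$, and we put $p_V=1$ and $p_R=p$. The \emph{$S$-walk} is the guided walk with every single update conditioned on drawing a vertex of $S$. For a hub $C$ let $C[S]$ consist of its edges inside $S$.

The \emph{tests} are the following $n^{O(1)}$ functions $E\to[0,1]$: the functions $\phi_Z$ with $Z\in\cZ$, the indicators $1_C$ of the hubs, and, for all $\sigma$ and $v$,
\[
\alpha_\sigma(e)=\frac Dk\sum_{u\in e}\frac{w(\sigma+u)}{\deg(\sigma)}\qquad\text{and}\qquad\beta_v(e)=\frac Dk\sum_{\sigma'\subseteq e}\frac{w(\sigma'+v)}{\deg(\sigma')}\,.
\]
For a test $\phi$ put $\|\phi\|=D+\sum_ew(e)\phi(e)$. Then
\[
\|\phi_Z\|\lesssim c(Z)\,,\qquad\|1_C\|\lesssim w(C)\,,\qquad\|\alpha_\sigma\|\le2D\,,\qquad\|\beta_v\|\le2D\,.
\]
For any schedule $s$ let $\phi^S_s(e)$ be the expected value of $\phi$ at the end of the $S$-walk which follows $s$ from a uniformly random ordering of $e$.

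\begin{dfn}
A family $\mathcal X$ of edges, with repetitions allowed, is \emph{$\lambda$-light in $S$} if $\sum_{e\in\mathcal X}\phi^S_s(e)\lesssim\lambda\|\phi\|$ for all tests $\phi$ and all schedules $s$ of length at most $L$. A set $F\subseteq V$ is \emph{sparse in $S$} if $\sum_{v\in F\cap S}w(\sigma+v)\lesssim\theta p_S\deg(\sigma)$ for all $\sigma$.
\end{dfn}

Each application of Lemma~\ref{lem:conn} below raises the hidden exponent and lowers the permitted length of $s$ by $5T$. No family arises from more than nine successive applications, and so we do not record this. The tests $\alpha_\sigma$ show that the vertices of a $\theta p_S$-light family are sparse in $S$.

There are $e^{O(L)}$ pairs $(\phi,s)$, and we always have $\lambda\ge\theta^5$. Hence Chernoff's inequality shows the following, which we use without further comment. If a random family consists of independent parts of size $\lesssim1$ and satisfies the bounds for being $\lambda$-light in expectation, then it is $\lambda$-light with probability at least $1-e^{-L}$.

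\begin{lemma}[Reservoir Lemma]\label{lem:res}
There is $R\subseteq V$ such that for $S\in\{V,R\}$ the following holds.
\begin{enumerate}
\item\label{r:step} An update of the $S$-walk which keeps $\sigma$ draws $v$ with probability at most $\frac{6k\,w(\sigma+v)}{p_S\deg(\sigma)}$.
\item\label{r:mix} Following a fair schedule of length at least $T$, the $S$-walk from any start ends in a hub with probability at least $1/2$. If it starts in $C[S]$, then it ends in any given ordered edge $y$ of $C[S]$ with probability $(1\pm\frac12)w(y)/w(C[S])$.
\item\label{r:light} $\sum_ew(e)\phi^S_s(e)\lesssim\|\phi\|$ for all tests $\phi$ and all schedules $s$ of length at most $L$.
\item\label{r:small} $\sum_{v\in R}w(\sigma+v)\le2p\deg(\sigma)$ for all $\sigma$, and $R$ is covered by a family of edges which is $p$-light in $V$.
\end{enumerate}
\end{lemma}

Before the proof we record a consequence of mixing. Suppose that~\ref{r:step} holds and that the second half of~\ref{r:mix} holds with some $T'\lesssim1$ in place of $T$. Let $x$ and $y$ be ordered edges of $C[S]$, and fix a fair schedule of length $t\in[3T',5T']$. The \emph{bridge} from $x$ to $y$ is the $S$-walk from $x$ conditioned on ending in $y$. Its \emph{new} vertices are those of the $t-k$ draws which do not survive in $y$. Mixing and reversibility give the following.
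\begin{equation}\label{eq:bridge}
\parbox{.85\textwidth}{If we omit $T'$ consecutive updates of a bridge, then the joint law of the two remaining parts is at most three times the law of two independent $S$-walks, one running forwards from $x$ and one running backwards from $y$.}
\end{equation}
Every new vertex is drawn either by the first half running forwards or by the second half running backwards. Moreover, for any two new vertices we can choose the omitted updates at the beginning, in the middle, or at the end so that both are drawn by the remaining parts. Hence the new vertices fail to be distinct with probability $\lesssim1/(p_SD)$.

\begin{proof}[Proof of Lemma~\ref{lem:res}]
For $S=V$, parts~\ref{r:step} and~\ref{r:mix} follow from Lemmas~\ref{lem:hubs} and~\ref{lem:mix}. Fix a schedule of length $t\le L$, and let $\nu$ be the measure of the guided walk started from $w$. By reversibility,
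\begin{equation}\label{eq:back}
\nu\le\nu_0+\dots+\nu_t\,,
\end{equation}
where under $\nu_j$ we take $x^t$ according to $w$ and go backwards, first by $j$ updates within a hub and then by $t-j$ free updates. This gives~\ref{r:light} for $S=V$.

Let $R$ contain every vertex independently with probability $p$. Choose for every $v$ an edge $e_v\ni v$, independently and according to $w$. With high probability $(e_v)_{v\in R}$ is $p$-light in $V$, and for all $\sigma$ and $Y\in\cC\cup\{E\}$ the edges $\sigma+v\in Y$ with $v\in R$ have weight $(1\pm1/L)p\deg_Y(\sigma)$. This gives~\ref{r:step} and~\ref{r:small}. It also shows that a walk of length $t\le L$ which draws only vertices of $R$ satisfies
\begin{equation}\label{eq:compare}
\tfrac13p^{-t}\le\frac{\text{its probability as an $R$-walk}}{\text{its probability as a $V$-walk}}\le3p^{-t}\,.
\end{equation}

For~\ref{r:mix}, consider a probability distribution $\pi$ on sets $A$ of size at most $L$ such that $\pi(B\subseteq A)\le q^{|B|}$ for all $B$, where $q\lesssim D^{-1/2}$. The variable $\sum_{A\subseteq R}\pi(A)p^{-|A|}$ has mean $1$, and
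\[
\sum_{A\cap A'\ne\varnothing}\pi(A)\pi(A')p^{-|A\cap A'|}\le(1+q/p)^L-1\le2Lq/p\,.
\]
By Janson's inequality~\cite[Theorem~2.14]{JLR}, with the sets repeated according to their weights, the variable is at least $1/2$ with probability at least $1-e^{-L^2}$. We apply this to $e^{O(L)}$ distributions, which come from all hubs, starts, ends, and fair schedules in the following three ways.

The first is a random edge of a hub $C$. This gives $w(C[R])\ge p^kw(C)/2$.

The second is the set of vertices drawn by a $V$-walk of length $T_0$, conditioned on their being distinct and on the walk ending in a hub. By~\eqref{eq:compare}, the $R$-walk is in a hub after $T_0$ updates with probability at least $1/12$. Iterating gives the first half of~\ref{r:mix}.

The third is the set of new vertices of a bridge of length $3T_0$ for the $V$-walk, conditioned on their being distinct. The required bound holds by~\eqref{eq:bridge}, since one of the two halves has to draw at least half of $B$. By~\eqref{eq:compare}, the $R$-walk of length $3T_0$ from any start in $C$ ends in any given ordered edge $y$ of $C[R]$ with probability at least $p^{-k}w(y)/(24w(C))$. These bounds add up to at least $1/48$. So every $3T_0$ updates contract the total variation distance to the stationary distribution on $C[R]$ by a factor $47/48$, and the second half of~\ref{r:mix} follows.

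It remains to prove~\ref{r:light} for $S=R$. By~\eqref{eq:compare} it suffices to bound the sum $Y$ of $\nu(x^0,\dots,x^t)\phi(x^t)p^{-t}$ over all walks that draw only vertices of $R$. Expanding the power gives
\[
\EE Y^{L^2}\le\max_{|F|\le L^3}\EE(Y\mid F\subseteq R)^{L^2}.
\]
Under this conditioning, a walk contributes in expectation at most its measure times $\phi(x^t)p^{-|x^t\cap F|-m}$. Here $m$ counts those draws of the reversed walk which lie in $F$ or repeat an earlier vertex. So~\eqref{eq:back} yields
\[
\EE(Y\mid F\subseteq R)\le(L+1)\Big(\sum_ew(e)\phi(e)+|F|p^{-k}\Big)\Big(1+\frac{2L^3(2k+1)}{pD}\Big)^{L}\le4L\|\phi\|\,.
\]
By Markov's inequality, $Y\le12L\|\phi\|$ with probability at least $1-e^{-L^2}$.
\end{proof}

\subsection{Connecting Lemma}
We fix such a set $R$. A \emph{request} in $S$ is of one of two kinds. An \emph{extension} prescribes a start $x$ and a fair schedule of length at most $5T$. It asks for a possible $S$-walk, which has to end in a hub if the length is at least $T$, and all vertices it draws are called new. A \emph{connection} prescribes ordered edges $x$ and $y$ of some $C[S]$ and a fair schedule of length between $3T$ and $5T$. It asks for a possible bridge. The prescribed edges are the \emph{roots}.

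\begin{lemma}[Connecting Lemma]\label{lem:conn}
Let $S\in\{V,R\}$, let $F$ be sparse in $S$, and let $\theta^5\le\lambda\le\theta p_S$.
\begin{enumerate}
\item\label{c:req} Every list of requests whose roots are $\lambda$-light in $S$ can be satisfied so that all new vertices are distinct and avoid $F$, and the edges of the walks are $\lambda$-light in $S$.
\item\label{c:seed} If $S=V$ and $m_C\lesssim\lambda w(C)$ for all hubs $C$, then there are disjoint edges avoiding $F$, with $m_C$ of them in $C$, which are $\lambda$-light both in $V$ and in $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each request take the random $S$-walk or the bridge. By Lemma~\ref{lem:res}\,\ref{r:step} and~\eqref{eq:bridge}, its new vertices meet $F$ or repeat with probability $\lesssim\theta$. We condition on this not happening and, where required, on ending in a hub. This increases probabilities by a factor of at most $4$. Then we sample $10TK^2$ independent candidates for each request.

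An extension, or either half of a bridge, is dominated up to a constant factor by an $S$-walk from a root. Appending a schedule to such a walk gives another $S$-walk from that root. So with high probability the edges of all candidates together are $\lambda$-light in $S$. By the tests $\beta_v$ and Lemma~\ref{lem:res}\,\ref{r:step}, the expected number of candidates in which $v$ is new is $\lesssim\lambda/p_S$, and hence at most $1$. So with high probability every vertex is new in at most $K^2$ candidates. Then the graph joining candidates with a common new vertex has maximum degree $\Delta\le5TK^2$. By Haxell's theorem~\cite{Haxell}, disjoint vertex classes of size at least $2\Delta$ have an independent transversal. This proves~\ref{c:req}.

For~\ref{c:seed} we argue in the same way with candidates chosen from $C$ according to $w$. Such an edge meets $F$ with probability $\lesssim\theta$, by Lemma~\ref{lem:hubs}\,\ref{h:deg}. Every edge $e$ is sampled $\lesssim\lambda w(e)$ times in expectation, so lightness follows from Lemma~\ref{lem:res}\,\ref{r:light}.
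\end{proof}

With the cyclic schedule, Lemma~\ref{lem:conn} extends tight paths into hubs and, for lengths divisible by $k$, joins tight paths inside a hub. We need one more schedule. A \emph{joint} is a pair $(\ba,\bb)$ of disjoint $(k-1)$-tuples such that $\ba\bb$ is a tight path. A \emph{chain} is a sequence
\[
\bb_1,\ba_1,\bb_2,\ba_2,\dots,\bb_m,\ba_m
\]
of disjoint $(k-1)$-tuples such that all $\ba_i\bb_i$ and $\ba_i\bb_{i+1}$ are tight paths. Its joints are the pairs $(\ba_i,\bb_i)$. The \emph{zigzag} schedule repeats $1,2,\dots,k-1,k,k-1,\dots,2$. Starting from an ordered edge $(u,\ba)$, the updates $1,\dots,k-1$ draw a tuple $\bb$ and run through the edges of $\ba\bb$. Then the updates $k,\dots,2$ draw a tuple $\ba'$ from right to left and run through the edges of $\ba'\bb$, and so on. Thus a simple zigzag walk yields an alternating sequence of tuples, and every part of it from a $\bb$ to an $\ba$, read in either direction, is a chain. In particular, a zigzag connection of length $k+m(2k-2)$ from $(u,\ba)$ to $(\bb,u')$ yields a chain with $m$ joints for which $\ba\bb_1$ and $\ba_m\bb$ are tight paths too.

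A tight path \emph{leads} from $C$ to $C'$ if its first edge lies in $C$ and its last edge in $C'$. A chain leads from $C$ to $C'$ if it comes from a walk whose first edge contains $\bb_1$ and lies in $C$, and whose last edge contains $\ba_m$ and lies in $C'$. By the edges of the chain we mean the edges of that walk.

\begin{lemma}\label{lem:wires}
There are families $\cW_1$, $\cW_2$, $\cW_4$ of tight paths and a family $\cW'_2$ of chains, whose members are all disjoint and are called \emph{wires}, with the following properties. For every $Z$, a family with index $i$ has at least $\theta^ic(Z)$ members leading from $Z$ to $\cC\sm Z$, and its edges are $\theta^i$-light in $V$. The edges of $\cW_4$ are also $\theta^4$-light in $R$. The set $W$ of all vertices of wires is sparse in $R$.
\end{lemma}

\begin{proof}
For each of the four families, sample every simple excursion of length at most $2T_0$ independently, with probability equal to its measure. We use the cyclic schedule for paths and the zigzag schedule for chains. With high probability every vertex lies in $\lesssim1$ samples, so that every sample meets at most $\Delta\lesssim1$ others. By Lemma~\ref{lem:exc}, Chernoff's inequality, and~\eqref{eq:karger}, with high probability each family has at least $c(Z)/\Delta'$ samples leaving $Z$, for all $Z$ and some $\Delta'\lesssim1$.

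Mark each sample of a family with index $i$ with probability $4\theta^i\Delta'(\Delta+1)^2$, and keep the marked samples which meet no other marked sample. A marked sample is kept with probability at least $1/2$. Among the samples leaving $Z$ we can select a proportion $(\Delta+1)^{-2}$ which are kept independently of each other. So the lower bounds follow from Chernoff's inequality and~\eqref{eq:karger}.

Over both random choices, the marked samples are independent, and those of index $i$ use an edge $e$ at most $K^{O(1)}\theta^iw(e)$ times in expectation. Hence Lemma~\ref{lem:res}\,\ref{r:light} gives the lightness. By Lemma~\ref{lem:res}\,\ref{r:small}, their contribution to $\sum_{v\in W\cap R}w(\sigma+v)$ has mean $\lesssim\theta p\deg(\sigma)$. Each of them contributes $\lesssim\deg(\sigma)/D$, so Chernoff's inequality gives the sparseness. Finally, we use Lemma~\ref{lem:conn} to extend the zigzag excursions at both ends by at most $2k$ updates, avoiding $R$ and the kept samples, so that they begin with a whole $\bb$ and end with a whole $\ba$. These extensions stay in their hubs.
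\end{proof}

We regard a path or chain leading from $C$ to $C'$ as an arc of a multidigraph on $\cC$. The \emph{excess} of $Z$ is the number of arcs entering $Z$ minus the number leaving it, and the digraph is \emph{balanced} if all excesses vanish. The max-flow min-cut theorem, \eqref{eq:racke}, and Lemma~\ref{lem:wires} give the following.
\begin{equation}\label{eq:balance}
\parbox{.85\textwidth}{If the excess of every $Z\in\cZ$ is $\lesssim\theta^{i+1}c(Z)$ in absolute value, then the digraph can be balanced by adding some wires from any one family with index $i$.}
\end{equation}
By~\eqref{eq:phi}, the assumption holds if the arcs are traced by sequences of consecutively adjacent edges which together are $\theta^{i+1}$-light.

\subsection{Absorbing Lemma}
The vertices to be absorbed are those of
\[
R^*=(R\sm W)\cup V(\cW_4)\,.
\]

\begin{lemma}[Absorbing Lemma]\label{lem:abs}
There is a set $A\subseteq V\sm R^*$, sparse in $V$, which contains two ordered edges $g^-_C$ and $g^+_C$ of every hub $C$. These \emph{gates} are disjoint and $\theta^5$-light in $R$, and they have the following property.

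Let $\cP$ be a family of disjoint tight paths, each beginning with some $g^+_C$, ending with some $g^-_{C'}$, and otherwise avoiding $A$, such that every gate is used. Then for every $R'\subseteq R^*\sm V(\cP)$ there is a tight cycle with vertex set $A\cup V(\cP)\cup R'$.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:conn} boundedly many times with $S=V$. Each time $F$ consists of $R$, $W$, and all vertices chosen before. All families involved are $\theta$-light, so $F$ stays sparse. We begin by choosing the gates with Lemma~\ref{lem:conn}\,\ref{c:seed}.

\smallskip\noindent\emph{Step 1: absorbers.}
Every $v\in R^*$ lies in an edge of the cover of $R$ or of a wire in $\cW_4$, and these edges are $\theta^3$-light. Put $v$ in position $k$ and update the positions $1,\dots,k-1$ twice. This yields a tight path $\ba v\bb$. By zigzag extensions into hubs we obtain one chain ending with $\ba$ and one beginning with $\bb$. Their concatenation is the \emph{absorber} of $v$. It leads from a hub to a hub and is like a chain, except that $\ba_i\bb_{i+1}$ is replaced by $\ba_iv\bb_{i+1}$ for one index $i$. The edges of the absorbers are $\theta^3$-light.

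\smallskip\noindent\emph{Step 2: networks.}
At a hub $C$ there begin or end $N\lesssim\theta^2w(C)$ absorbers and chains of $\cW'_2$, by the test $1_C$. A Bene\v s network~\cite{Benes} is a digraph with at least $N$ inputs, as many outputs, $O(N\log2N)$ vertices, and bounded degrees, in which any two equally large sets of inputs and outputs are joined by disjoint paths. We take one for each hub $C$. The last joints of the absorbers and chains leading to $C$ serve as inputs, and the first joints of those leading from $C$ serve as outputs. All other vertices of the network are represented by new joints in $C$, obtained from Lemma~\ref{lem:conn}\,\ref{c:seed} and $k-1$ updates. For every arc from $(\ba,\bb)$ to $(\ba',\bb')$ we make a zigzag connection from $\ba$ to $\bb'$ in $C$.

Let $\Gamma$ be the digraph on all joints obtained so far, including those of the absorbers and of $\cW'_2$, whose arcs join consecutive joints. For every arc from $(\ba,\bb)$ to $(\ba',\bb')$ the sequence $\ba\bb'$ is a tight path, except that for one arc in the absorber of each $v$ this is true of $\ba v\bb'$ instead.

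\smallskip\noindent\emph{Step 3: strands.}
Extend the tight path $\ba\bb$ of every joint of $\Gamma$ by $T$ vertices at both ends, so that it leads from a hub to a hub. These paths and $\cW_2$ are $\theta^2$-light. By~\eqref{eq:balance} we can add some members of $\cW_1$ to balance them. We call all these paths \emph{strands}. At each hub $C$ we count $g^-_C$ as one more end of a strand and $g^+_C$ as one more beginning. Then $C$ has the same number $m_C$ of ends and beginnings, and $1\le m_C\lesssim\theta w(C)$.

\smallskip\noindent\emph{Step 4: switches.}
Take a new joint $(\ba_m,\bb_m)$ in $C$ and a zigzag connection from $\ba_m$ to $\bb_m$ with joints $(\ba_i,\bb_i)$ for $1\le i<m$, where $m$ is even. Then all $\ba_i\bb_i$ and $\ba_i\bb_{i+1}$ are tight paths, with indices modulo $m$. For $1\le i\le m-2$ join $\bb_i$ to $\ba_{i+1}$ by a tight path in $C$. The result is a \emph{switch}. If we use all $\ba_i\bb_i$, then it is covered by a \emph{first lane} from $\ba_1$ to $\bb_{m-1}$ and a \emph{second lane} from $\ba_m$ to $\bb_m$. If we use all $\ba_i\bb_{i+1}$ instead, then it is covered by the two tight paths
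\[
\ba_1\bb_2\dots\ba_3\bb_4\ \dots\ \ba_{m-1}\bb_m\qquad\text{and}\qquad\ba_m\bb_1\dots\ba_2\bb_3\ \dots\ \ba_{m-2}\bb_{m-1}\,.
\]
So changing the state of a switch exchanges the ends of its two paths.

We build $m_C$ switches in $C$ and index them, the ends, and the beginnings by residues modulo $m_C$. For every $j$ we add three tight paths in $C$. They join the $j$-th end to the second lane of switch $j-1$, this lane to the first lane of switch $j$, and that lane to the $j$-th beginning. Let $A$ consist of the vertices of the strands, gates, switches, and these paths.

\smallskip\noindent\emph{Step 5: absorption.}
Let $\cP$ and $R'$ be given. By~\eqref{eq:balance}, the absorbers of the vertices in $R'$ can be balanced by some chains from $\cW'_2$. The networks then join these absorbers and chains into disjoint directed cycles of $\Gamma$, which use the exceptional arc of $v$ precisely when $v\in R'$. For a joint $(\ba,\bb)$ on one of these cycles we let $\ba$ be followed by the tuple $\bb'$ of the next joint, inserting $v$ on its exceptional arc. For every other joint we let $\ba$ be followed by $\bb$. For any states of the switches this partitions $A\cup V(\cP)\cup R'$ into tight cycles, and each of these cycles passes through a switch.

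Choose the states so that the number of cycles is least. The two paths of any switch then lie on the same cycle, since otherwise changing its state would merge two cycles. Consecutive switches of a hub are joined by a fixed path, so all switches of one hub lie on the same cycle. Every wire in $\cW_2$ is part of a fixed path between switches of the two hubs it joins, and these wires cross every cut of $\cC$. Hence there is only one cycle.
\end{proof}

\subsection{Path Cover Lemma}
The paths of the almost perfect cover may cross a cut far more often than the wires in $\cW_4$ do. So we need the crossings in the two directions to cancel almost exactly.

\begin{lemma}[Path Cover Lemma]\label{lem:cover}
If $U$ is sparse in $V$, then $H-U$ contains a family $\mathcal M$ of disjoint tight paths with the following properties.
\begin{enumerate}
\item\label{p:light} The first and last edges of the paths, together with one suitable edge of $H$ through each vertex outside $U\cup V(\mathcal M)$, are $\theta^5$-light in $R$.
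\item\label{p:net} For every $Z\in\cZ$ we have $\big|\sum_{P\in\mathcal M}h_Z(P)\big|\lesssim\theta^5c(Z)$, where $h_Z(P)=f_{e'}(Z)-f_e(Z)$ for a path $P$ with first edge $e$ and last edge $e'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\eps=\theta^5$, $\ell=\lceil1/\eps\rceil$, and $q=4\ell/D$, and take $w'$ from Lemma~\ref{lem:repair}. A free update for $w'$ draws any given vertex with probability at most $4/D$. Run the free walk for $w'$ with the cyclic schedule for $\ell-k$ steps, starting from the measure $\frac k\ell w'$. Let $\nu$ be the restriction of the resulting measure to simple walks, that is, to tight paths with $\ell$ vertices. Given the walk at any one time, it fails to be simple with probability at most $\ell q$. So the measure $\nu(B)$ of the paths containing a nonempty set $B\subseteq V\sm U$ satisfies
\[
\nu(B)\le q^{|B|-1}\,,\qquad\text{and}\qquad\nu(\{v\})\ge1-\ell q\quad\text{for all }v\notin U\,.
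\]
We claim that for any $e^{O(L)}$ functions $F$ from paths to $[0,1]$ there is a family $\mathcal M$ of disjoint paths such that all of them satisfy
\begin{equation}\label{eq:nibble}
\Big|\sum_{P\in\mathcal M}F(P)-\int F\,d\nu\Big|\le4\eps\Big(\int F\,d\nu+\frac1q\Big)\,.
\end{equation}

We use a continuous form of R\"odl's nibble~\cite{Rodl}, running from time $0$ to $\tau=\log(1/\eps)$. At first all vertices are alive, and a set is alive if all its vertices are. Put
\[
Y_B(t)=e^{t(\ell-|B|)}\sum_{\substack{P\supseteq B\\P\sm B\text{ alive}}}\nu(P)\qquad\text{and}\qquad Y_F(t)=e^{t\ell}\sum_{P\text{ alive}}F(P)\nu(P)\,.
\]
To these variables we assign the scales $b=q^{|B|-1}$ and $b=\int F\,d\nu+1/q$, respectively. At time $t$ an alive path $P$ is added to $\mathcal M$ at rate $(1-\eps)e^{t(\ell-1)}\nu(P)$, and then its vertices die. In addition, an alive vertex $v$ dies alone at rate $1-(1-\eps)Y_{\{v\}}$. We stop if some $Y$ differs from its initial value by more than $\eps b$.

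Until then all rates are nonnegative, each alive vertex dies at rate exactly $1$, and two vertices $u$, $v$ die together at rate at most $e^tY_{\{u,v\}}\le2q/\eps$. So an alive set of size $j\le\ell$ loses a vertex at a rate between $j-\ell^2q/\eps$ and $j$. Hence each $Y$ has total drift at most $2\ell^2q\tau b/\eps\le\eps b/2$. The death of $v$ lowers $Y_B$ by at most $e^tY_{B+v}$, and it lowers $Y_F$ by at most $e^tY_{\{v\}}$. So all jumps are at most $J=2\ell qb/\eps$, and the predictable quadratic variation is at most $2\ell Jb\tau$. By Freedman's inequality in continuous time~\cite[Lemma~2.1]{vdG}, a given $Y$ stops the process with probability at most $2\exp(-\eps^4/(40\ell^2q))$. There are at most $n^\ell+e^{O(L)}$ variables and $D\ge\theta^{-100}$, so with high probability we reach time $\tau$. The compensator of $\sum_{P\in\mathcal M}F(P)$ is then
\[
(1-\eps)\int_0^\tau e^{-t}Y_F(t)\,dt=\int F\,d\nu\pm3\eps b\,.
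\]
By the same inequality the sum is within $\eps b$ of it, except with probability $2\exp(-\eps^2/(6q))$. This proves the claim.

We apply~\eqref{eq:nibble} to three kinds of functions. The first is $\phi^R_s$ evaluated at the first or at the last edge of $P$. Its integral is $\lesssim\|\phi\|/\ell$ by Lemma~\ref{lem:res}\,\ref{r:light}, so the end edges are $\eps$-light in $R$.

The second is $\frac1\ell\sum_{v\in P}g(v)$, where $g(v)=\sum_{e\ni v}w(e)\phi^R_s(e)$. Since $\sum_vg(v)\lesssim\|\phi\|$ and $\ell/q\le D$, the sum of $g$ over the uncovered vertices is $\lesssim\eps\|\phi\|$. Choosing an edge through each uncovered vertex at random according to $w$ now gives~\ref{p:light}.

The third kind are the positive and negative parts of $h_Z$. By~\eqref{eq:phi} we have $\int|h_Z|\,d\nu\le6k\,c(Z)$. The integral of $h_Z$ over all walks vanishes by stationarity, and the walks which are not simple contribute at most $6k\ell q\,c(Z)$ to it. So~\eqref{eq:nibble} gives~\ref{p:net}.
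\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $A$ from Lemma~\ref{lem:abs} and apply Lemma~\ref{lem:cover} to $U=A\cup R^*$. From now on we use Lemma~\ref{lem:conn} with $S=R$, where $F$ consists of $W$ and the new vertices of the previous applications in $R$. All roots will be $\theta^4$-light in $R$, and $\theta^4=\theta p$. So $F$ stays sparse in $R$, and all new vertices lie in $R\sm W\subseteq R^*$.

First we place every vertex $v$ outside $U\cup V(\mathcal M)$ on a tight path $\ba v\bb$, as in Step~1 above. Next we extend these paths and the members of $\mathcal M$ by $T$ vertices at both ends, so that they lead from a hub to a hub. Likewise we extend every $g^+_C$ forwards and every $g^-_C$ backwards, staying in $C$. All edges added so far are $\theta^5$-light. By~\eqref{eq:phi} and Lemma~\ref{lem:cover}\,\ref{p:net}, in the digraph formed by the extended paths every $Z\in\cZ$ has excess $\lesssim\theta^5c(Z)$ in absolute value. By~\eqref{eq:balance} we can balance it with some wires from $\cW_4$. We extend these wires by $T$ vertices at both ends as well. Now all end edges lie inside $R$.

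Add a loop at every hub $C$, thought of as being entered through the extension of $g^-_C$ and left through the extension of $g^+_C$. Choose an Euler tour in each component of the resulting balanced digraph, and join consecutive arcs by tight connections in their common hub. Cutting the tours at the loops gives a family $\cP$ as in Lemma~\ref{lem:abs}, and it covers every vertex outside $A\cup R^*$. That lemma, with $R'=R^*\sm V(\cP)$, yields a tight Hamiltonian cycle.
\end{proof}

\section{Frameworks in graphs}\label{sec:ex}

In this section we prove Theorem~\ref{thm:ex}. We first treat dense hypergraphs, with prescribed vertex degrees, and then add up the resulting weightings over all neighbourhoods.

\subsection{Dense hypergraphs}

\begin{lemma}\label{lem:dense}
Let $k\ge2$, $\xi,\gamma\in(0,1]$, $\beta=\xi^3/32$, and $0<\tau\le\xi/4$. There is $\eta>0$ such that the following holds for large $n$. Let $H=(V,E)$ be $k$-uniform on $n$ vertices, let $E_0\subseteq E$ and $b\colon V\to[2\xi,1]$, and assume the following.
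\begin{enumerate}
\item\label{d:conn} With unit weights, every $Y\subseteq E$ with $|Y\cap E_0|\le|E_0|/2$ has $\partial Y\ge\gamma|Y\cap E_0|$.
\item\label{d:clique} For every vertex $v$ there are at least $\xi n^k$ edges $Q\in E_0$ such that $Q+v$ spans a complete hypergraph on $k+1$ vertices.
\item\label{d:space} Whenever $b-\xi\le b'\le b$ and $E'\subseteq E_0$ misses at most $2\tau n^k$ edges of $E_0$, some weighting of $E'$ with weights at most $n^{1-k}/\tau$ has $\deg(v)\le b'(v)$ for all $v$ and $\sum_v(b'(v)-\deg(v))\le\beta n$.
\end{enumerate}
Then there is a weighting $w$ with $\deg(v)=b(v)$ for all $v$ which is spread with $D=\eta n$, vanishes on at most $2\tau n^k$ edges of $E_0$, has nonzero weights at least $\eta n^{1-k}$, and satisfies
\begin{equation}\label{eq:expand}
\partial X\ge\eta\min\{w(X),w(E\sm X)\}\qquad\text{for every set $X$ of ordered edges.}
\end{equation}
\end{lemma}

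\begin{proof}
We use unit weights until the last paragraph. For $Y\subseteq E$ put
\[
B(Y)=\sum_\sigma\min\{2k\deg_Y(\sigma),\ \deg_{E\sm Y}(\sigma)+\gamma\tau n\}\ge\partial Y\,,
\]
and choose $C\subseteq E$ maximising $|C\cap E_0|-\tau|C|-B(C)/\gamma$. Comparison with $E$ gives $|E_0\sm C|\le2\tau n^k$. Every nonzero $\deg_C(\sigma)$ is at least $\gamma\tau n/(2k)$, since otherwise deleting the edges containing $\sigma$ would lower $B$ by at least $(k+1)\deg_C(\sigma)$. For $Y\subseteq C$ we have $B(C\sm Y)\le B(C)-B(Y)+(2k+1)\partial_CY$. So maximality and~\ref{d:conn} give $(2k+1)\partial_CY\ge\gamma\tau|Y|$ whenever $|Y\cap E_0|\le|E_0|/2$. Thus $\min\{|Y|,|C\sm Y|\}=O(\partial_CY)$ for all $Y\subseteq C$.

For every $v$ take the edges $Q\in C$ from~\ref{d:clique}, and repeatedly delete all those containing a $(k-1)$-set which lies in fewer than $\xi n/4$ of them. A family $\cK_v$ of size at least $\xi n^k/4$ remains. Let $C_v$ consist of the edges $\sigma+v$ with $\sigma\subseteq Q\in\cK_v$, and replace $E$ by $C\cup\bigcup_vC_v$. Now all nonzero degrees of $(k-1)$-sets are $\Omega(n)$, and every edge contains some $\sigma$ with $\deg_C(\sigma)>0$. For such a $\sigma$ and any $Y\subseteq E$,
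\[
\deg_Y(\sigma)\le\frac{2k}{\gamma\tau}\Big(\deg_{Y\cap C}(\sigma)+\min\{\deg_Y(\sigma),\deg_{E\sm Y}(\sigma)\}\Big)\,.
\]
Hence $\min\{|Y|,|E\sm Y|\}=O(\partial Y)$ for all $Y\subseteq E$.

Let $X$ be a set of ordered edges, and apply this to $X^{(1)}$ and $X^{(k!)}$. By~\eqref{eq:sym}, either $X$ or its complement has size $O(\partial X)$, or $X$ splits all but $O(\partial X)$ edges. The ordered edges of a complete hypergraph on $k+1$ vertices are connected by updates. So every such clique with a split edge contains a member of a minority. There are $\Omega(n^{k+1})$ cliques, and each edge lies in at most $n$ of them. Thus $\partial X=\Omega(n^k)$ in the last case. This proves~\eqref{eq:expand}, with a suitable constant, for every weighting of $E$ whose values are all $\Theta(n^{1-k})$.

To find such a weighting, give every edge the weight $\xi n^{1-k}$. Then add a weighting from~\ref{d:space}, with $E'=C\cap E_0$, for the remaining demands. Distribute the deficit of each $v$ evenly over $C_v$, which has at least $\xi n^{k-1}/4$ members. Now every vertex $v$ exceeds $b(v)$ by some $r(v)\in[0,4\beta/\xi]$. Put $t=r(v)/|\cK_v|$. For each $Q\in\cK_v$ subtract $t/k$ from the $k$ edges through $v$ in $Q+v$, and add $t(k-1)/k$ to $Q$. This corrects the degree of $v$ and changes no other degree. Over all $v$, an edge loses at most $16\beta\xi^{-2}n^{1-k}=\xi n^{1-k}/2$. So all weights are $\Theta(n^{1-k})$.
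\end{proof}

We shall verify~\ref{d:conn} as follows. Suppose that $|E_0|=\Omega(n^k)$ and that
\begin{equation}\label{eq:walks}
\parbox{.85\textwidth}{for any disjoint $e,e'\in E_0$ there are some $m=O(1)$ and $\Omega(n^m)$ sets $B$ of $m$ further vertices such that $e\cup e'\cup B$ contains a sequence of consecutively adjacent edges from $e$ to $e'$.}
\end{equation}
If $e\in Y$ and $e'\notin Y$, then $e\cup e'\cup B$ contains an edge from a minority for $Y$. For some $m$ there are $\Omega(|Y\cap E_0|n^{k+m})$ such triples $(e,e',B)$, and each edge lies in $O(n^{k+m})$ of them. So~\ref{d:conn} holds for some $\gamma>0$.

\subsection{Proof of Theorem~\ref{thm:ex}}
The edges split by $X$ have weight at most $k!\min\{w(X),w(E\sm X)\}$. So for $b=1$ the weighting of Lemma~\ref{lem:dense} is a $(K,K^M)$-framework when $n$ is large.

\smallskip\noindent\emph{Case~\ref{ex:deg}.}
Let $E_0$ consist of all $k$-cliques. Any $k$ vertices have at least $\eps n$ common neighbours, so assumption~\ref{d:clique} of Lemma~\ref{lem:dense} holds for some $\xi\le\eps/4$. We prove~\eqref{eq:walks} by induction on $k$, the case $k=1$ being trivial. Pick $u\in e$, $u'\in e'$, and one of the $\Omega(n^{k-1})$ cliques $\sigma$ of order $k-1$ in $N(u)\cap N(u')$. The graphs induced on $N(u)$ and $N(u')$ satisfy the degree condition for $k-1$. So we can join $e-u$ to $\sigma$ in the first and $\sigma$ to $e'-u'$ in the second.

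For~\ref{d:space}, sample $s$ vertices independently with probabilities proportional to $b'$, where $s$ is a large multiple of $k$, and let $\tau$ be small in terms of $s$. With probability at least $1-\beta$ they are distinct, span no member of $E_0\sm E'$, and induce minimum degree at least $(1-1/k)s$. In that case choose a $K_k$-factor on them, by the Hajnal--Szemer\'edi theorem~\cite{HS}. Give each clique $\frac1s\sum_vb'(v)$ times the probability that it is chosen. This weighting is as required.

\smallskip\noindent\emph{Case~\ref{ex:dense}.}
We verify the assumptions of Lemma~\ref{lem:dense} for every $b\colon V\to[\mu^2,1]$. By~\cite[Lemma~2.1]{EMRSS}, a $(\rho,d)$-dense graph on $n$ vertices has at least $(d^{\binom k2}-k(k-1)\rho)n^k$ ordered $k$-cliques. So any $\alpha n$ vertices span at least $\kappa(\alpha)n^k$ cliques, where $\kappa(\alpha)=d^{k^2}\alpha^k/(2\cdot k!)$, provided that $\rho$ is small in terms of $\alpha$, $d$, and $k$. Put
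\[
\xi=\tfrac12\min\{\kappa(\mu/2),\mu^2\}\qquad\text{and}\qquad\tau=\tfrac1{10}\min\{\xi,\kappa(\beta)\}\,.
\]
Call a $(k-1)$-clique \emph{connectable} if it lies in at least $\tau n$ cliques of order $k$. Let $E_0$ consist of the $k$-cliques all of whose $(k-1)$-subsets are connectable. At most $\tau n^k$ cliques lie outside $E_0$. Since $\delta(G)\ge\mu n/2$, assumption~\ref{d:clique} holds.

For~\ref{d:space} take a maximal weighting obeying the upper bounds. All members of $E'$ inside the set of unsaturated vertices have the maximum weight, so there are at most $\tau n^k$ of them. As $\kappa(\beta)>4\tau$, fewer than $\beta n$ vertices are unsaturated.

Finally, \cite[Lemma~3.1]{EMRSS} states that if $\rho$ is small in terms of $d$, $\mu$, $\tau$, and $k$, then any two disjoint ordered connectable cliques are the ends of $\Omega(n^m)$ tight paths in $K_k(G)$ with $m$ inner vertices, for some bounded $m$. This gives~\eqref{eq:walks}.

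\smallskip\noindent\emph{Case~\ref{ex:local}.}
Write $n_v=|N(v)|$. Adjacent vertices $u$ and $v$ have at least $\mu(n_v-1)$ common neighbours, so $\mu\le n_v/n_u\le1/\mu$. Apply the previous case to $G[N(v)]$ with $b(u)=\mu n_v/n_u$, and divide the resulting weighting by $\mu n_v$. We obtain a weighting $w_v$ of total weight $\Theta(1)$ in which every $u\in N(v)$ has degree $1/n_u$. Hence $w=\sum_vw_v$ has all vertex degrees $1$. It is spread with $D=\eta\,\delta(G)\ge K^M$, and its nonzero weights are at least $\eta n^{-k}\ge e^{-K}$. The boundary is superadditive in the weighting, so~\eqref{eq:expand} gives
\begin{equation}\label{eq:sum}
\partial X\ge\eta\sum_v\min\{w_v(X),w_v(E\sm X)\}
\end{equation}
for every set $X$ of ordered edges. This implies aperiodicity.

If $u$ and $v$ are adjacent and $n_u\le n_v$, then their common neighbourhood spans at least $\kappa(\mu/2)n_v^k$ cliques. At most $6\tau n_v^k$ of these lie outside the support of $w_u$ or of $w_v$. So $\sum_e\min\{w_u(e),w_v(e)\}>2\eta'$ for some constant $\eta'>0$. Given $X\subseteq E$, call $v$ \emph{red} if $w_v(X)\le\eta'$ and \emph{blue} if $w_v(E\sm X)\le\eta'$. No vertex has both colours, and no red vertex is adjacent to a blue one.

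If no vertex is blue, then $w_v(X)=O(\min\{w_v(X),w_v(E\sm X)\})$ for all $v$, and~\eqref{eq:sum} gives $w(X)=O(\partial X)$. The case without red vertices is symmetric. Otherwise the uncoloured vertices contain a minimal set $B$ whose deletion disconnects $G$. Since $G$ is connected, some $v\in B$ has neighbours in two components of $G-B$. Applying the inseparability of $G[N(v)]$ to a smallest component of $G[N(v)]-B$ gives $|B|\ge\mu n_v/2$. By~\eqref{eq:sum} we get $\partial X\ge\eta\eta'|B|\ge K^M$. So $w$ is inseparable.

\smallskip\noindent\emph{Case~\ref{ex:power}.}
We may assume that $G$ is the $m$-th power of a cycle, where $m=\lceil(\log n)^{M+1}\rceil$. Every neighbourhood is the union of two cliques of order $m$, and a third clique meets each of them in $\lfloor m/2\rfloor$ vertices. So it is $(o(1),1/2)$-dense and $\mu_0$-inseparable for an absolute constant $\mu_0>0$, and case~\ref{ex:local} applies.\qed

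\section{Concluding remarks}\label{sec:rem}

The inseparability of the neighbourhoods in Theorem~\ref{thm:ex}\,\ref{ex:local} cannot be replaced by high connectivity of the graph. In the line graph of $K_{m,m}$ every neighbourhood is the union of two cliques and hence uniformly dense. But two triangles sharing an edge lie in the same maximal clique, so there is no square of a Hamiltonian cycle.

Some form of aperiodicity is needed in Theorem~\ref{thm:main}, since otherwise all tight cycles may have length divisible by $k$. If $k$ divides $n$, we do not know whether it can be omitted. This would in particular cover $k$-partite hypergraphs, which our theorem excludes. We used aperiodicity only in Lemmas~\ref{lem:hubs}\,\ref{h:in} and~\ref{lem:repair}.

We made no attempt to optimise the exponent $M$. It would be interesting to know whether the assumption $K\ge\log n$ is necessary. Finally, Theorem~\ref{thm:EMRSS} is accompanied in~\cite{EMRSS} by a bandwidth theorem, and our results have no such counterpart. It is natural to ask whether a framework on $K_k(G)$ as in Theorem~\ref{thm:main} forces every spanning $k$-colourable graph of bounded bandwidth, when the framework is formed by large blow-ups of cliques.

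\end{document}
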